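\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bE}{\mathbf{E}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\diag}{diag}

\title{Quasipolynomial Hitting Sets of Nearly Polylogarithmic Dimension for Noncommutative Rational Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

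\begin{document}
\maketitle

\begin{abstract}
A black-box identity test for noncommutative rational formulas has two costs: the number of matrix tuples it queries, and their dimension. Assuming a conjecture of Bogdanov and Wee, Arvind, Chatterjee, Ghosal, Mukhopadhyay and Ramya constructed hitting sets of dimension $O(\log s)^{h+1}$ for formulas of size $s$ and inversion height $h$. Their size bound is quasipolynomial only for constant $h$. Later unconditional constructions use matrices of dimension at least polynomial in $s$. We make both costs small at once, with no hardness assumption. In characteristic zero, and in every fixed positive characteristic, we prove the following.
\begin{itemize}
\item Rational formulas of size $s$ in $n$ variables, of any inversion height, have an explicit strong hitting set of size $(ns)^{(\log s)^{3+o(1)}}$ and dimension $(\log s)^{O(\log\log s)}$. For constant height the size is $(ns)^{(\log s)^{2+o(1)}}$.
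\item The hitting set comes from one explicit tuple of matrices in $(\log s)^{3+o(1)}$ commuting parameters, at which every nonzero formula of size $s$ is defined and invertible.
\end{itemize}
The main tool is a way of composing two matrix substitutions so that they act on the same space instead of on a tensor product. It rests on the Weyl algebra in positive characteristic.
\end{abstract}

\section{Introduction}

A \emph{noncommutative rational formula} over a field $\F$ is built from constants and variables $x_1,\ldots,x_n$ by additions, multiplications and inversions. Its \emph{size} is its number of nodes. Its \emph{inversion height} is the largest number of inversions on a path from a leaf to the root. The formula is \emph{defined} at a tuple of square matrices, over $\F$ or an extension, if every inversion is applied to an invertible matrix. It is \emph{nonzero} if it is defined and nonzero at some tuple. Equivalently, it represents a nonzero element of the free skew field \cite{Ami66}.

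Deciding whether a formula is nonzero is the \emph{rational identity testing} problem (RIT) of Hrube\v{s} and Wigderson \cite{HW15}. It has deterministic polynomial-time white-box algorithms \cite{GGOW16,IQS18} and a randomized polynomial-time black-box algorithm \cite{DM17}. Arvind, Chatterjee and Mukhopadhyay \cite{ACM24} gave a hitting set of quasipolynomial size. A recent preprint of OpenAI \cite{OAI26b} gives one of polynomial size over $\mathbb Q$. For division-free formulas and algebraic branching programs (ABPs), a single explicit tuple is now known to suffice \cite{OAI26a,OAI26c,BLMSSS26,Lu26}.

All these black-box tests use matrices of dimension at least polynomial in the size $s$. The known obstruction is exponentially smaller. The standard polynomial of degree $2k$ vanishes on $k\times k$ matrices \cite{AL50} and has formulas of size $2^{O(k)}$, so dimension $\Omega(\log s)$ is necessary. Randomized tests of polylogarithmic dimension are known for restricted division-free classes, such as sparse polynomials \cite{AJMR17} and homogeneous circuits of constant depth \cite{LS26}.

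\subsection{Unconditional derandomization of RIT in small dimension}

Bogdanov and Wee \cite{BW05} suggested that the standard polynomial is essentially the cheapest identity.

\begin{conjecture}\label{conj:bw}
Every nonzero polynomial identity of $\M_k(\F)$ requires ABPs of size $2^{\Omega(k)}$.
\end{conjecture}

\begin{definition}[\cite{ACGMR22}]
A set of matrix tuples is a \emph{strong hitting set} for a class of rational formulas if every nonzero formula in the class is defined and invertible at one of the tuples.
\end{definition}

Arvind, Chatterjee, Ghosal, Mukhopadhyay and Ramya \cite{ACGMR22} derived strong hitting sets from Conjecture~\ref{conj:bw}, for inversion height $h\le\beta\log s/\log\log s$ with $\beta<1$. For a constant $\gamma$, the matrices have dimension about $(\gamma\log s)^{h+1}$, and the size is
\[
\bigl(snh(\gamma\log s)^{2h+2}\bigr)^{O(h(\gamma\log s)^{2h+2})}.
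\]
We remove the conjecture and the restriction on the height, and we make the exponent of the size linear in $h$. Throughout, $s\ge4$, logarithms have base two, and $\bar h=1+\min\{h,\log s\}$. Implied constants depend only on the characteristic.

\begin{theorem}\label{thm:main}
Let $\F$ have characteristic zero or a fixed prime characteristic. The rational formulas over $\F$ with $n$ variables, size at most $s$ and inversion height at most $h$ have a strong hitting set of
\[
\text{size}\quad (ns)^{O(\bar h\,\log^2 s\,(\log\log s)^4)}
\qquad\text{and dimension}\quad (\log s)^{O(\log\log s)}.
\]
It can be constructed in deterministic time polynomial in this size bound. The entries are integers in characteristic zero, and otherwise lie in a finite field with $(ns)^{O(\log\log s)}$ elements.
\end{theorem}

The size is asymptotically smaller than the conditional bound of \cite{ACGMR22} for every $h\ge1$. The dimension is smaller once $h$ exceeds a constant multiple of $\log\log s$. Compared with \cite{ACM24,OAI26b}, the dimension is reduced almost exponentially.

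A bound on the dimension alone would not give Theorem~\ref{thm:main}. Generic matrices of dimension $(\log s)^{\Theta(\log\log s)}$ have too many entries for a quasipolynomial search. We obtain the theorem from a substitution with only polylogarithmically many parameters.

\begin{theorem}\label{thm:generator}
In the setting of Theorem~\ref{thm:main}, there is an explicit tuple $G=(G_1,\ldots,G_n)$ of matrices of dimension $(\log s)^{O(\log\log s)}$ at which every nonzero formula in the class is defined and invertible. Its entries are polynomials with integer coefficients, of degree $ns^{O(\log\log s)}$, in $O(\bar h\log^2s\,(\log\log s)^3)$ commuting indeterminates. They can be evaluated with $n(\log s)^{O(\log\log s)}$ ring operations.
\end{theorem}

\begin{corollary}\label{cor:circuits}
Over these fields, rational \emph{circuits} of size $s$ in at most $s$ variables have a randomized black-box identity test that uses $\poly(s)$ random bits, $s^{O(\log s)}$ field operations, and one query of dimension $s^{O(\log s)}$.
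\end{corollary}

\begin{remark}
The best possible statement would be a hitting set of polynomial size and dimension $O(\log s)$. We do not reach it, and we do not prove Conjecture~\ref{conj:bw}. Our hitting set has more tuples than that of \cite{OAI26b}. Our method also does not cover a characteristic that is large compared with $s$.
\end{remark}

\subsubsection{Proof Sketch}

Suppose that a tuple $X$ of dimension $N$ handles the lower half of the inversions. Suppose also that a tuple $Y$ of dimension $N$ handles every problem as hard as the upper half. One can expand the formula around $X$, as in \cite{Vol18,ACGMR22}, and substitute $Y$ for the entries of the perturbation. This gives dimension $N^2$, and it is the reason why $h$ appears in the exponent in \cite{ACGMR22}. We achieve dimension $cN$, where $c$ is polylogarithmic in $s$.

In characteristic $p$, when $N$ is a power of $p$, we move $X$ into a Weyl division algebra. Every nonzero element of this algebra is a Laurent series of matrices whose leading coefficient is \emph{scalar}. So, to leading order, the computation at $X$ leaves its $N$-dimensional space untouched, and $Y$ can use the same space. This resembles the reuse of occupied registers in catalytic computation \cite{BC92,BCKLS14}.

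The scalar leading coefficients may cancel one another. To prevent this we take a direct sum of copies of $X$ with independent parameters, which we call \emph{colors}. With enough colors, the leading terms form a new problem of the same size and half the height. We prove this by the elementary modifications of Langton \cite{Lan75}, used for noncommutative determinants by Hirai \cite{Hir19}. We then show that polylogarithmically many colors suffice. That step is a form of rank concentration \cite{ASS13,GKST15}.

The same composition squares the degree of the polynomials that can be handled, so $O(\log\log s)$ rounds are enough. The copies of $X$ share all their old parameters and differ only in a few new ones, as in the seed merging of Forbes and Shpilka \cite{FS13}. Thus the number of parameters roughly doubles in each round, instead of being multiplied by $c$. Finally, characteristic zero is reduced to characteristic two by taking leading terms $2$-adically.

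\subsection*{Organization}
Section~\ref{sec:prelim} sets up the model and collects facts on coefficient spans and the Weyl algebra. Section~\ref{sec:colors} constructs the leading terms and bounds the number of colors. Section~\ref{sec:main} proves Theorems~\ref{thm:main} and~\ref{thm:generator}. Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear pencils and rational formulas}

We use two known theorems.

\begin{theorem}[\cite{FR04,DM17}]\label{thm:shrunk}
Let $K$ be an infinite field and let $L=A_0+\sum_{i}A_ix_i$ with $A_i\in\M_m(K)$. Exactly one of the following holds.
\begin{enumerate}
\item Some subspace $Z\subseteq K^m$ satisfies $\dim\sum_{i\ge0}A_iZ<\dim Z$, and $L$ is singular at every matrix tuple.
\item For every $M\ge m$, the pencil $L$ is invertible at some tuple in $\M_M(K)^n$.
\end{enumerate}
\end{theorem}

Two formulas with nonempty domains are \emph{equivalent} if they agree wherever both are defined.

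\begin{theorem}[\cite{HW15}]\label{thm:balance}
A rational formula of size $s$ with nonempty domain is equivalent to one of depth $O(\log s)$, and hence of size $s^{O(1)}$ and inversion height $O(\log s)$.
\end{theorem}

\subsection{Realizations and towers}

Our induction needs a class that is closed under taking leading terms. Let $F$ be an infinite field and let $C$ be a division algebra of finite dimension $|C|$ over $F$. For indeterminates $u$, the algebra $C\otimes_FF(u)$ is again a division algebra.

A \emph{point} of dimension $M$ is a tuple $X\in\M_M(K)^n$, where $K$ is any extension field of $F$. It is \emph{generic} if its entries are new indeterminates. Expressions with coefficients in $C$ are evaluated in $C\otimes_F\M_M(K)$. Determinants are taken over $K$, through the left regular representation of $C$.

\begin{definition}
A \emph{realization} $g$ of size $m$ over $C$ consists of matrices $P,Q\in\M_m(C)$ and a label from $\{x_1,\ldots,x_n\}$ on each row except the last. Let $\Pi_i$ be the diagonal projection onto the rows labelled $x_i$. For a point $X$ put
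\[
\mathbf X=\sum_i\Pi_i\otimes X_i,\qquad L(X)=P-\mathbf XQ,\qquad H(X)=QL(X)^{-1},\qquad g(X)=H(X)_{mm}.
\]
The realization is \emph{defined} at $X$ if $L(X)$ is invertible. It is \emph{nonzero} (or \emph{invertible}) at $X$ if it is defined there and $g(X)$ is nonzero (or invertible).
\end{definition}

Thus a realization is a square linear system in which each equation involves at most one variable. The right-hand side is $1$ in the last equation and $0$ elsewhere. The output is the last row $Q_m$ of $Q$ applied to the solution. Any other equation that has no variable gets an arbitrary label and a zero row in $Q$.

Let $L^+$ be $L$ with its last row replaced by $Q_m$. Then $\det L^+=\det L\cdot\det g$. So $g$ is invertible exactly where the polynomial $\Delta_g=\det L\cdot\det L^+$ is nonzero. If $g$ is defined at $X$, then $L(X+E)=(I-\bE H(X))L(X)$, which gives the Taylor expansion
\begin{equation}\label{eq:taylor}
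H(X+E)=\sum_{j\ge0}H(X)\bigl(\bE H(X)\bigr)^j .
\end{equation}
We also view $H(X)$ as an $M\times M$ matrix with entries in $\M_m(C)\otimes K$, and call these entries its \emph{blocks}.

\begin{definition}
A \emph{tower} $T$ of height $h$ over $C$ is a finite set of realizations, each with a \emph{level} in $\{1,\ldots,h\}$, such that:
\begin{itemize}
\item[(T1)] each realization is nonzero at some point;
\item[(T2)] each realization is defined at every point where all those of smaller level are invertible.
\end{itemize}
Levels may be empty. The \emph{weight} $\|T\|$ is $m^2|C|$, where $m$ is the largest size in $T$. A point \emph{hits} $T$ if all realizations of $T$ are invertible at it.
\end{definition}

A realization of level one is defined everywhere. Hence $\det L$ is a nonzero constant in each dimension, and $H(X)$ is polynomial in the entries of $X$. In its expansion at $0$, the word $\omega=x_{i_1}\cdots x_{i_v}$ has coefficient $H_\omega=H(0)\Pi_{i_1}H(0)\cdots\Pi_{i_v}H(0)$. The \emph{order} of the realization is the least length of a word with $(H_\omega)_{mm}\ne0$. The order is less than $m^2|C|$, by the following form of Sch\"utzenberger's bound.

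\begin{fact}\label{fact:short}
Let $\cA\subseteq\M_m(C)$ be an $F$-subspace. If some product $A_0\Pi_{i_1}A_1\cdots\Pi_{i_v}A_v$ with all $A_j\in\cA$ has a nonzero $(m,m)$ entry, then some such product with $v<m^2|C|$ does.
\end{fact}

\begin{proof}
The spans of the products with $v\le0$, $v\le1$, and so on, form an increasing chain of nonzero subspaces of $\M_m(C)$. The chain is constant as soon as two consecutive terms agree.
\end{proof}

The next construction is a variant of the linearization in \cite{HW15}.

\begin{proposition}\label{prop:formula}
For a nonzero formula $\Phi$ over $F$ of size $s$ and inversion height $h$, there is a tower over $C=F$ of height $h+1$ that is hit exactly where $\Phi$ is defined and invertible. It has at most $s$ realizations, each of size at most $2s$.
\end{proposition}

\begin{proof}
Give each node of a formula an input unknown $i$ and an output unknown $o$. Using subscripts for the children of the node, impose the equations
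\[
\begin{array}{ll}
\text{leaf labelled }\ell: & o=\ell\, i,\\
\text{sum}: & i_1=i,\quad i_2=i,\quad o=o_1+o_2,\\
\text{product}: & i_2=i,\quad i_1=o_2,\quad o=o_1,\\
\text{inverse}: & i_1=o,\quad o_1=i.
\end{array}
\]
The last equation prescribes $i$ at the root, and the output is $o$ at the root. The system is square. Where the formula is defined, induction shows that the input of a node determines all unknowns in its subtree, and that its output is the value of the subformula times its input. So the realization is defined there and has the same value as the formula.

Take this realization for $\Phi$ and for every subformula that is inverted. Let its level be one more than the inversion height of the subformula. Condition (T1) holds at a point where $\Phi$ is nonzero. Condition (T2) and the claim about hitting follow by induction on the level.
\end{proof}

\subsection{Coefficient spans}

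Let $V$ be an $F$-space and $K$ an extension of $F$. For $\Psi\in V\otimes K$, let $\langle\Psi\rangle_F$ be the smallest subspace $V'\subseteq V$ with $\Psi\in V'\otimes K$. If $\Psi$ is a polynomial, this is the span of its coefficients.

\begin{lemma}\label{lem:span}
Let $\dim V\le2^r$ and $\Psi\in V\otimes F(u)$, where $u=(u_1,\ldots,u_\kappa)$.
\begin{enumerate}
\item[(a)] Put $u^j=(u_1^j,\ldots,u_\kappa^j)$. The vectors $\Psi(u^j)$ for $1\le j\le2^r$ span $\langle\Psi\rangle_F\otimes F(u)$.
\item[(b)] Partition $u$ into groups. For a set $I$ of groups, let $u^I$ be obtained by replacing the variables of these groups by new indeterminates. Then
\[
\sum_{|I|\le r}\langle\Psi(u^I)\rangle_{F(u)}=\langle\Psi\rangle_F\otimes F(u).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Clear denominators and replace $V$ by $\langle\Psi\rangle_F$. Fix a monomial order. In a suitable basis, the coordinates $\psi_1,\ldots,\psi_d$ of $\Psi$ have distinct leading monomials $\mathfrak m_1\prec\cdots\prec\mathfrak m_d$, where $d\le2^r$.

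(a) In $\det(\psi_i(u^j))_{i,j\le d}$, the term of a permutation $\varrho$ has leading monomial $\prod_i\mathfrak m_i^{\varrho(i)}$. Removing an inversion of $\varrho$ strictly increases this monomial. So the term of the identity cannot cancel, and the determinant is nonzero.

(b) Otherwise there are $\beta_i\in F[u]$, not all zero, with $\sum_i\beta_i(u)\psi_i(u^I)=0$ whenever $|I|\le r$. Consider $\sum_i\beta_i(u)\psi_i(u_1y_1,\ldots,u_\kappa y_\kappa)$, and let $\chi(y)$ be its leading coefficient as a polynomial in $u$. Then $\chi$ is a nonzero combination of the $d$ monomials $\mathfrak m_i(y)$. It vanishes whenever all but at most $r$ groups of $y$ are set to $1$.

We claim that a nonzero polynomial with this vanishing property has at least $2^{r+1}$ terms, which is a contradiction. The claim is trivial for $r=-1$. It is vacuous if $r\ge0$ and there are no groups. Otherwise, expand $\chi$ in the monomials of the first group. Each coefficient has the vanishing property for $r-1$. If only one coefficient is nonzero, it has the property for $r$. Induction on the number of groups proves the claim in both cases.
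\end{proof}

\subsection{The Weyl algebra}\label{sec:weyl}

From now on $F$ has characteristic $p>0$, unless stated otherwise. Let $N=p^t$. On $\F_p[z_1,\ldots,z_t]/(z_1^p,\ldots,z_t^p)$, let $\xi_i$ be multiplication by $z_i$ and let $\eta_i=\partial/\partial z_i$. Then $\xi_i^p=\eta_i^p=0$ and $[\eta_i,\xi_i]=I$, and all other pairs commute. The monomials $\xi^e\eta^f$ with $e,f\in\{0,\ldots,p-1\}^t$ form a basis of $\M_N(\F_p)$; see \cite{Rev73}.

Take indeterminates $a=(a_1,\ldots,a_t)$, $b=(b_1,\ldots,b_t)$ and $\mu$. The \emph{rounding} of a matrix $X=\sum x_{ef}\,\xi^e\eta^f$ is
\[
\widetilde X=\sum x_{ef}\,(\xi+\mu a)^e(\eta+\mu b)^f .
\]
Setting $a=b=0$ recovers $X$. Tuples are rounded componentwise. Moving a point into a division algebra is also a key step in \cite{IQS18,ACM24}. We need the additional property that leading coefficients are scalar.

\begin{lemma}\label{lem:weyl}
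Let $\lambda$ be a tuple of indeterminates, $k=F(\lambda,a,b)$ and $\pi=1/\mu$. There is a division ring $\cD\subseteq C\otimes\M_N(k(\pi))$ that contains $C$, $\pi$ and the rounding of every matrix over $F[\lambda]$, with the following property. Every nonzero element of $\cD$ has a Laurent expansion
\[
\pi^w\bigl(f\otimes I_N+O(\pi)\bigr),\qquad 0\ne f\in C\otimes k,
\]
and every such $f$ occurs.
\end{lemma}

\begin{proof}
Put $\mathbf a_i=a_i+\pi\xi_i$ and $\mathbf b_i=b_i+\pi\eta_i$. Then $[\mathbf b_i,\mathbf a_i]=\pi^2$, $\mathbf a_i^p=a_i^p$ and $\mathbf b_i^p=b_i^p$. Let $\mathcal R$ be the ring generated by these matrices and $C[\lambda,\pi]$.

A nonzero element of $\mathcal R$ can be written as $\pi^w\sum c_{ef}\mathbf a^e\mathbf b^f$ with $c_{ef}\in C[\lambda,\pi]$, not all divisible by $\pi$. Its leading coefficient is $\sum c_{ef}(\lambda,0)a^eb^f\otimes I_N\ne0$. Hence $\mathcal R$ is a domain. It is a finite module over the central subring $F[\lambda,\pi,a^p,b^p]$. Inverting the nonzero elements of this subring gives a finite-dimensional domain over a field, which is a division ring $\cD$.

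The leading coefficients of $\cD$ have the stated form. They include all nonzero elements of $C[\lambda,a,b]$ and are closed under quotients, so every $f$ occurs. Roundings lie in $\cD$ because $\xi_i+\mu a_i=\mathbf a_i/\pi$ and $\eta_i+\mu b_i=\mathbf b_i/\pi$.
\end{proof}

We call $w$ the \emph{valuation}. Let $\cO\subseteq\cD$ be the ring of elements of nonnegative valuation. Its residue ring is $\cO/\pi\cO=C\otimes k$.

\begin{corollary}\label{cor:round}
If a realization is nonzero at $X\in\M_N(F[\lambda])^n$, then it is invertible at $\widetilde X$. A realization that is nonzero at some point is invertible at some point.
\end{corollary}

\begin{proof}
The realization is nonzero at $\widetilde X$, since $\widetilde X$ specializes to $X$. Its value lies in $\cD$, so it is invertible. For the second statement, Theorem~\ref{thm:shrunk} shows that the realization is defined at some point in every large dimension. Taking a direct sum, it is nonzero at a point whose dimension is a power of $p$. As $F$ is infinite, we can choose this point over $F$ and round it.
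\end{proof}

\section{Leading Terms and Colors}\label{sec:colors}

\subsection{Colored realizations}

Let $k=F(\tau)$ for indeterminates $\tau=(\tau_1,\ldots,\tau_e)$. A \emph{color} is an $e$-tuple in an extension field that is algebraically independent over $F$. Every element of $C\otimes k$ can be evaluated at a color.

A \emph{colored point} $(\sigma,E)$ of dimension $M$ consists of a point $E$ of dimension $M$ and a list $\sigma$ of $M$ colors in the same field. The colors may be repeated or algebraically dependent. An element $f\in C\otimes k$ acts as $f(\sigma)=\diag(f(\sigma_1),\ldots,f(\sigma_M))$.

A \emph{colored realization} has $P,Q\in\M_m(C\otimes k)$ and is evaluated through $L=P(\sigma)-\bE\,Q(\sigma)$. Note that $E$ need not commute with the coefficients. Formula~\eqref{eq:taylor} still holds. \emph{Colored towers} are defined by (T1) and (T2) with colored points, and their weight is again $m^2|C|$.

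For a list $\sigma$, let $\sigma^{[J]}$ be the concatenation of $J$ algebraically independent copies of $\sigma$.

\begin{fact}\label{fact:generic}
Suppose that a colored realization is defined (or nonzero) at a colored point of dimension $J_0$. Then for every list $\sigma$ and every multiple $J$ of $J_0$, it is defined (or nonzero) at $(\sigma^{[J]},E)$ for generic $E$.
\end{fact}

\begin{proof}
The given point is a specialization of the generic point on $J_0$ independent colors. Group the entries of $\sigma^{[J]}$ by their position in $\sigma$. This splits it into lists of $J$ independent colors, and hence into lists of $J_0$ independent colors. Take a direct sum.
\end{proof}

In the next lemma every row has a label, and $\mathbf x$ is the diagonal matrix of labels. A subspace is \emph{graded} if it is invariant under all the $\Pi_i$. The lemma says that singularity has a witness $W$ that does not depend on the colors.

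\begin{lemma}\label{lem:obstruction}
Let $P,Q\in\M_m(C\otimes k)$, and suppose that $P-\mathbf xQ$ is singular at every colored point. Then there is a graded right $C$-subspace $W\subseteq C^m$ such that
\[
U=\{v\in(C\otimes k)^m: Pv,\,Qv\in W\otimes k\}
\]
satisfies $\dim_{C\otimes k}U>\dim_CW$.
\end{lemma}

\begin{proof}
Regard $V=C^m$ as an $F$-space of dimension $m'$. Take $c>m'^2$ independent colors $\sigma_1,\ldots,\sigma_c$, and let $K=F(\sigma_1,\ldots,\sigma_c)$. Write $P_\alpha=P(\sigma_\alpha)$ and $Q_\alpha=Q(\sigma_\alpha)$. For a graded subspace $W\subseteq V\otimes K$, put
\[
U_\alpha(W)=\{v\in V\otimes K: P_\alpha v,\,Q_\alpha v\in W\},\qquad
\psi(W)=\sum_{\alpha=1}^c\bigl(\dim U_\alpha(W)-\dim W\bigr).
\]

Replace each $x_i$ by a $c\times c$ matrix of new variables. This gives an ordinary pencil on $(V\otimes K)^c$ with constant term $\mathbf P=\bigoplus_\alpha P_\alpha$, and it is singular everywhere. Let $Z$ be given by Theorem~\ref{thm:shrunk}. Let $W$ be spanned by all $\Pi_iQ_\alpha v_\alpha$ with $v\in Z$. The images of $Z$ under the coefficients of the pencil add up to $\mathbf PZ+W^c$. So the kernel of $\mathbf P:Z\to(\mathbf PZ+W^c)/W^c$ has dimension greater than $c\dim W$. This kernel lies in $\bigoplus_\alpha U_\alpha(W)$. Hence $\psi(W)>0$.

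The function $\psi$ is supermodular, so it has a unique smallest maximizer. Let $W$ now denote this maximizer. By uniqueness, it is invariant under right multiplication by $C$, and under the automorphisms of $K$ that permute the colors. Therefore $\dim U_\alpha(W)>\dim W$ for \emph{every} $\alpha$.

The entries of the reduced echelon basis of $W$ generate a field $K_0$ of transcendence degree at most $m'^2$ over $F$. Some $\sigma_\alpha$ is algebraically independent over $K_0$, since otherwise $K$ would have transcendence degree at most $m'^2+c(e-1)<ce$. So the kernel of $v\mapsto(P(\tau)v,Q(\tau)v)\bmod W$ has dimension greater than $\dim W$, for indeterminate $\tau$.

This rank condition, gradedness and $C$-invariance are polynomial equations over $F$ in the entries of the echelon basis. These entries are rational functions over the infinite field $F$. Specializing them to $F$ gives the required subspace.
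\end{proof}

\subsection{The leading term of a tower}

Now take $k$, $\cD$ and $\cO$ from Section~\ref{sec:weyl}, so that $\tau=(\lambda,a,b)$. For a list $\sigma=(\sigma_1,\ldots,\sigma_c)$, let $N\sigma$ be the list in which each color is repeated $N$ times. For $A\in\cD$ put $A_\sigma=\diag(A(\sigma_1),\ldots,A(\sigma_c))$. If $A\in\cO$ has residue $\bar A$, then
\begin{equation}\label{eq:residue}
A_\sigma\equiv\bar A(N\sigma)\pmod\pi .
\end{equation}

\begin{lemma}\label{lem:leading}
Let $T$ be a tower of height $h_1+h_2$, where $h_1\ge0$. Let $X$ be the rounding of a tuple in $\M_N(F[\lambda])^n$, and suppose that all realizations of level at most $h_1$ are invertible at $X$. For every sufficiently large integer $B$, there is a colored tower $\bar T$ of height $h_2$ with the following property.

It has one realization $\bar g$, of the same size as $g$, for each $g\in T$ of level greater than $h_1$. There is an integer $w_g$ such that, whenever $\bar g$ is defined at $(N\sigma,E)$, the realization $g$ is defined at $X_\sigma+\pi^BE$ and
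\begin{equation}\label{eq:leading}
g(X_\sigma+\pi^BE)=\pi^{w_g}\bigl(\bar g(N\sigma,E)+O(\pi)\bigr).
\end{equation}
\end{lemma}

Here $E$ is an arbitrary tuple of $cN\times cN$ matrices that does not involve $\pi$. It acts on the same space as $X_\sigma$.

\begin{proof}
Fix $g$ of level greater than $h_1$, and substitute $x\mapsto X+\pi^Bx$. This gives a realization whose matrices, again called $P$ and $Q$, have entries in $\cD$. We evaluate it through $P_\sigma-\bE Q_\sigma$. Give its last row a label $z$ of its own.

A \emph{move} replaces $(P,Q)$ by $(APA',AQA')$. Here $A'\in\mathrm{GL}_m(\cD)$, the matrix $A\in\mathrm{GL}_m(C(\pi))$ is block diagonal with respect to the labels, and $A_{mm}$ is a power of $\pi$. A move replaces $H$ by $AHA^{-1}$, so it preserves $g$. It multiplies $\det L$ and $\det L^+$ by the same nonzero factor, which is independent of $E$.

\medskip\noindent\emph{Step 1: normalizing a pencil.}
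Consider a pencil $P-\mathbf xQ$ over $\cD$, with all rows labelled, that is invertible at some $(\sigma,E)$. We show that moves make its entries lie in $\cO$, with a reduction modulo $\pi$ that is invertible at some colored point.

First scale the columns so that the entries lie in $\cO$. If the reduction is singular everywhere, take $W$ and $U$ from Lemma~\ref{lem:obstruction}. Make $W$ a coordinate subspace by a graded base change over $C$. Make $U$ a coordinate subspace by a base change over $C\otimes k$, lifted to $\cO$. In the columns of $U$, the entries outside the rows of $W$ are now divisible by $\pi$. Divide the columns of $U$ by $\pi$, and multiply the rows of $W$ by $\pi$. The entries stay in $\cO$. Since $\dim U>\dim W$, the valuation of the determinant at $(\sigma,E)$ strictly decreases. This valuation is a nonnegative integer, so the process stops.

\medskip\noindent\emph{Step 2: construction of $\bar g$, and (T1).}
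Let $q_J$ consist of $J$ independent colors and a generic $E$ of dimension $JN$. Then $X_\sigma+\pi^BE$ is itself generic. So $g$ is nonzero at $q_J$ for all sufficiently divisible $J$.

Apply Step 1 to $L$, regarded as a pencil in which $z$ has coefficient zero. By Fact~\ref{fact:generic} and \eqref{eq:residue}, there is a $J_0$ such that $\det L$ now has valuation $0$ at $q_J$ for all multiples $J$ of $J_0$. So the valuations of the entries of $g=Q_mL^{-1}e_m$ at these $q_J$ have a lower bound independent of $J$. Let $w=w_g$ be their minimum. If it is attained at $q_J$, then it is attained for all multiples of $J$, as we see by restricting $E$ to block diagonal matrices.

Multiply $Q_m$ by $\pi^{-w}$. Let $\mathcal L$ be the pencil $P-\mathbf xQ$ that includes the variable $z$ in its last row. Then
\[
\det\mathcal L=\det L\cdot\det(I-z\,\pi^{-w}g).
\]
At $q_J$, with $z$ generic, the last factor has valuation $0$, because it is integral and equals $1$ at $z=0$. Apply Step 1 to $\mathcal L$. Afterwards $P$ and $Q$ have entries in $\cO$. Moreover $\det\mathcal L$, and hence $\det L$, has valuation $0$ at $q_J$ for all sufficiently divisible $J$.

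Let $\bar g$ be the reduction of this realization modulo $\pi$. Then \eqref{eq:residue} gives \eqref{eq:leading}, and the choice of $w$ gives (T1). Let the level of $\bar g$ be the level of $g$ minus $h_1$.

\medskip\noindent\emph{Step 3: (T2).}
Suppose that all $\bar g'$ of smaller level than $\bar g$ are invertible at some colored point. We must show that $\bar g$ is defined there. Tensor the point with $I_N$, and take a direct sum of independent copies of it. This changes neither the hypothesis nor the conclusion. By Fact~\ref{fact:generic}, we may therefore assume that the point is $(N\sigma,E_0)$, where $\det L_{\bar g}(N\sigma,E)$ is a nonzero polynomial in $E$.

By (T2) for $T$ and the Nullstellensatz, in this dimension $\det L_g$ divides a power of $\prod\Delta_{g'}$, where $g'$ ranges over the realizations of $T$ of smaller level than $g$. Substitute $X_\sigma+\pi^BE$ and take leading coefficients in $\pi$. This preserves divisibility. Up to nonzero factors independent of $E$, the leading coefficients are as follows.
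\begin{itemize}
\item For $\det L_g$ it is $\det L_{\bar g}$.
\item For $\Delta_{g'}$ with $g'$ of level greater than $h_1$, it is $\Delta_{\bar g'}$.
\item For $\Delta_{g'}$ with $g'$ of level at most $h_1$, it is $1$. Indeed, $L_{g'}(X)$ and $L^+_{g'}(X)$ are invertible over $\cD$, and we choose $B$ larger than the pole orders of their inverses.
\end{itemize}
So $\det L_{\bar g}$ divides a power of $\prod\Delta_{\bar g'}$, and it is nonzero at $E_0$.
\end{proof}

\subsection{Few colors suffice}\label{sec:few}

Assume $e\ge1$, and fix independent colors $\sigma_1,\sigma_2,\ldots$. A \emph{$c$-point} is a colored point whose colors are among $\sigma_1,\ldots,\sigma_c$. It is \emph{balanced} if each of these occurs equally often.

Let $\Theta$ be the $c\times c$ diagonal matrix of the first coordinates of $\sigma_1,\ldots,\sigma_c$. Let $\Sigma$ be the cyclic shift with $\Sigma_{\alpha,\alpha+1}=1$ and $\Sigma_{c,1}=\beta$, where $\beta$ is a new indeterminate. To a tuple $Y=(Y_{ijl})$ of $nc^2$ matrices we attach the balanced $c$-point $E(Y)$ given by
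\begin{equation}\label{eq:EY}
E(Y)_i=\sum_{0\le j,l<c}\Theta^j\Sigma^l\otimes Y_{ijl}.
\end{equation}
The matrices $\Theta^j\Sigma^l$ form a basis of the $c\times c$ matrices. So every balanced $c$-point has this form, after permuting coordinates and extending the field.

\begin{lemma}\label{lem:freeze}
There are a field $F'\supseteq F$ and a division algebra $C'$ over $F'$, with $|C'|=c^2|C|$, such that the following holds. For every colored realization $g$ of size $m$, there is an ordinary realization $g'$ over $C'$ of size at most $(c^2+1)m$. It is defined at $Y$ exactly when $g$ is defined at $E(Y)$, and it has the same value.
\end{lemma}

\begin{proof}
Let $K=F(\sigma_1,\ldots,\sigma_c)$, let $\phi$ shift the colors cyclically, and put $F'=K^\phi(\beta)$. Identify $f\in K$ with $\diag(f,\phi f,\ldots,\phi^{c-1}f)$. Then $\Sigma f=\phi(f)\Sigma$ and $\Sigma^c=\beta$. Let $C'$ be the $F'$-algebra generated by $C$, $K$ and $\Sigma$. It has dimension $c^2|C|$. It is a central localization of the skew polynomial ring $(C\otimes K)[\Sigma;\phi]$, which is a domain. Hence it is a division algebra. Extending scalars to $K(\beta)$ identifies it with $C\otimes\M_c(K(\beta))$.

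The algebra $C'$ contains $\Theta$ and the values of the entries of $P$ and $Q$. Consider an equation $P_\varrho v-x_iQ_\varrho v=0$ of $g$. Introduce $c^2$ new unknowns $v_{\varrho jl}$, and replace the equation by
\[
v_{\varrho jl}=y_{ijl}Q_\varrho v\quad(0\le j,l<c),\qquad
P_\varrho v=\sum_{j,l}\Theta^j\Sigma^lv_{\varrho jl}.
\]
Doing this for all labelled rows gives $g'$.
\end{proof}

\begin{lemma}\label{lem:palette}
Let $T$ be a colored tower of height $h$ and weight at most $2^r$. Suppose that either
\begin{enumerate}
\item[(a)] $c>hr^2$, or
\item[(b)] $h=1$, the values of all realizations are polynomials in $E$ of degree less than $2^\delta$, and $c>r\delta$.
\end{enumerate}
Then some balanced $c$-point hits $T$. Consequently, the realizations $g'$ of Lemma~\ref{lem:freeze} form an ordinary tower $T'$ of height $h$ with $\|T'\|\le4c^6\|T\|$.
\end{lemma}

\begin{proof}
In this proof, the matrices of a $c$-point have entries in $F$. Since $F$ is infinite, this does not affect the existence of $c$-points with given nonvanishing properties.

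Fix $g\in T$. Let $\cA_c\subseteq\M_m(C)$ be the sum of the spaces $\langle\Psi\rangle_F$, where $\Psi$ ranges over the blocks of $H$ at all $c$-points, of any dimension, where $g$ is defined.

\begin{claim}\label{claim:double}
For every $c$ and $i$, we have $\cA_c\,\Pi_i\,\cA_c\subseteq\cA_{c+r}$.
\end{claim}

\noindent\emph{Proof of Claim.}
Let $\Psi_1(\sigma)$ and $\Psi_2(\sigma)$ be blocks at two $c$-points, viewed as functions of $\sigma=(\sigma_1,\ldots,\sigma_c)$. In the second point, replace a set $I$ of at most $r$ colors by new ones. Take the direct sum of the two points, and add a matrix unit to the upper right corner of its $i$th matrix. The result is a $(c+r)$-point. By \eqref{eq:taylor}, for the appropriate matrix unit it has the block $\Psi_1(\sigma)\Pi_i\Psi_2(\sigma^I)$. Hence
\[
\Psi_1(\sigma)\,\Pi_i\,\langle\Psi_2(\sigma^I)\rangle_{F(\sigma)}\subseteq\cA_{c+r}\otimes F(\sigma).
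\]
Sum over $I$ and use Lemma~\ref{lem:span}(b). This gives $\Psi_1(\sigma)\Pi_i\langle\Psi_2\rangle_F\subseteq\cA_{c+r}\otimes F(\sigma)$. Therefore $\langle\Psi_1\rangle_F\,\Pi_i\langle\Psi_2\rangle_F\subseteq\cA_{c+r}$, which proves the claim.

\medskip
For (a), put $c_\ell=1+\ell r^2$. We show by induction that, for every $c\ge c_\ell$, all realizations of level at most $\ell$ are invertible at some balanced $c$-point. This is vacuous for $\ell=0$. Let $q$ be such a $c_{\ell-1}$-point for $\ell-1$, and let $g$ have level $\ell$.

By (T2), $g$ is defined at $q$. So it is defined at the direct sum $q^*$ of $J$ independent copies of $q$. By Fact~\ref{fact:generic}, for suitable $J$ the function $g$ is not identically zero on the list of colors of $q^*$. So its Taylor series at $q^*$ is nonzero. The blocks of $H(q^*)$ have their coefficient spans in $\cA_{c_{\ell-1}}$. By \eqref{eq:taylor}, some product
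\[
A_0\Pi_{i_1}A_1\cdots\Pi_{i_v}A_v,\qquad A_j\in\cA_{c_{\ell-1}},
\]
has a nonzero $(m,m)$ entry. By Fact~\ref{fact:short} we may take $v<2^r$. Applying Claim~\ref{claim:double} along a binary tree of depth at most $r$ puts this product in $\cA_{c_\ell}$. Thus $g$ is nonzero at a $c_\ell$-point. The same is true of the realizations of smaller level.

Now let $c\ge c_\ell$. The direct sum of the images of such a point under the cyclic shifts of the $c$ colors is balanced. So each realization of level at most $\ell$ is nonzero at a balanced $c$-point. By Lemma~\ref{lem:freeze} and Corollary~\ref{cor:round}, each is invertible at one. Generic matrices, of a dimension divisible by all the dimensions that occur, make them invertible simultaneously. This completes the induction.

For (b), use the same argument with $q$ the zero point of one color. The degree bound gives $v<2^\delta$, so $1+r\delta$ colors suffice.

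The last assertion follows from Lemma~\ref{lem:freeze}. Condition (T1) has just been proved, (T2) is inherited from $T$, and $(c^2+1)^2c^2\le4c^6$.
\end{proof}

\section{Derandomization of RIT in Small Dimension}\label{sec:main}

A \emph{generator} is a tuple of matrices over a polynomial ring $\F_p[u]$, whose dimension is a power of $p$. The indeterminates $u$ are its \emph{parameters}. We regard it as a point over $F(u)$, whatever the field $F$ of the tower is.

Fix an integer $r=2^\rho$. A tower has \emph{type} $j$ if
\begin{itemize}
\item $j\le\rho$, its height is $1$, and all its realizations have order at most $2^{2^j}$; or
\item $j\ge\rho$, and its height is at most $2^{j-\rho}$.
\end{itemize}
For $j=\rho$ and weight at most $2^r$, the two conditions agree, by Fact~\ref{fact:short}. Below, ``all towers'' includes all choices of $F$ and $C$.

\subsection{The composition}

Let $X(u)$ be a generator for $n$ variables. Let $Y(u')$ be a generator for $nc^2$ variables, with disjoint parameters and the same dimension $N$. For $\lambda=(\lambda_1,\lambda_2)$ define
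\[
\theta_l(\lambda)=\sum_{j=0}^{r-1}(\lambda_1\lambda_2^l)^{p^j},\qquad
\gamma_i(u,\lambda)=u_i\prod_{l=0}^{r-1}\Bigl(1+\theta_l(\lambda)\bigl(u_i^{2^l}-1\bigr)\Bigr).
\]
If $\lambda_2$ generates $\F_{p^r}$ over $\F_p$ and $\lambda_1\in\F_{p^r}$, then $\theta_l$ is the trace of $\lambda_1\lambda_2^l$. So $(\theta_0,\ldots,\theta_{r-1})$ takes every value in $\{0,1\}^r$. Therefore
\begin{equation}\label{eq:curve}
\text{for each $1\le j\le2^r$, some $\lambda\in\F_{p^r}^2$ satisfies $\gamma(u,\lambda)=u^j$.}
\end{equation}

Let $\widehat X(\tau)$ be the rounding of $X(\gamma(u,\lambda))$, where $\tau=(\lambda,a,b)$. Take independent copies $\sigma_1,\ldots,\sigma_c$ of $\tau$ and a new parameter $\varepsilon$. With $E(Y)$ as in \eqref{eq:EY}, define
\[
X\star_cY=\diag\bigl(\widehat X(\sigma_1),\ldots,\widehat X(\sigma_c)\bigr)+\varepsilon\,E(Y).
\]
This is a generator of dimension $cN$. Its parameters are $u$, $u'$, $\mu$, $\beta$, $\varepsilon$, and the $c(2+2\log_pN)$ coordinates of the colors. In particular, all $c$ diagonal blocks share $u$.

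\begin{lemma}\label{lem:compose}
Let $j\ge1$, $c>r2^{j-1}$ and $4c^6S\le2^r$. If $X$ and $Y$ hit all towers of type $j-1$ and weight at most $4c^6S$, then $X\star_cY$ hits all towers of type $j$ and weight at most $S$.
\end{lemma}

\begin{proof}
Let $T$ be such a tower. We apply Section~\ref{sec:colors} over the ground field $F(u)$, to the tuple $\widehat X$. Each $\Delta_g(X\star_cY)$ is a polynomial in the parameters. It suffices to show that it is nonzero after substituting $\mu=1/\pi$ and $\varepsilon=\pi^B$, for some $B$.

\medskip\noindent\emph{Case $j>\rho$.}
Put $h=2^{j-1-\rho}$, so that $T$ has height at most $2h$ and $c>hr^2$. The first $h$ levels form a tower, which $X$ hits. By \eqref{eq:curve}, $\widehat X$ specializes to $X$, so it hits this tower too. Setting $\varepsilon=0$ shows the same for $X\star_cY$.

Lemma~\ref{lem:leading} turns the other levels into a colored tower $\bar T$ of height $h$. Lemma~\ref{lem:palette}(a) turns $\bar T$ into an ordinary tower of type $j-1$ and weight at most $4c^6S$, which $Y$ hits. So every $\bar g$ is invertible at $E(Y)$. Each color occurs exactly $N$ times in $E(Y)$. By \eqref{eq:leading}, $g$ is invertible at $\widehat X_\sigma+\pi^BE(Y)$.

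\medskip\noindent\emph{Case $j\le\rho$.}
Put $d=2^{2^{j-1}}$. We may assume that $T$ consists of one realization $g$, of order at most $d^2$. Choose a word $\omega$ of length at most $d^2$ with $(H_\omega)_{mm}\ne0$. Split it as $\omega_0x_{i_1}\omega_1\cdots x_{i_v}\omega_v$, where $v<d$ and each $\omega_l$ has length at most $d$. Then
\[
H_\omega=H_{\omega_0}\Pi_{i_1}H_{\omega_1}\cdots\Pi_{i_v}H_{\omega_v}.
\]

Let $\cA$ be the sum of the spaces $\langle\Psi\rangle_F$ over the blocks $\Psi$ of $H(X(u))$. For a row $\mathbf v$ and a column $\mathbf w$ over $C$, the function $\mathbf vH\mathbf w$ has an everywhere defined realization of size $m+1$. Its equations are $Ly=\mathbf wy'$ and $y'=1$, and its output is $\mathbf vQy$. If $\mathbf vH_{\omega_l}\mathbf w\ne0$, this realization has order at most $d$, so $X$ hits it. Then $\mathbf vA\mathbf w\ne0$ for some $A\in\cA$. Replacing the factors $H_{\omega_l}$ one at a time, we find $A_0,\ldots,A_v\in\cA$ with
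\[
(A_0\Pi_{i_1}A_1\cdots\Pi_{i_v}A_v)_{mm}\ne0 .
\]

By \eqref{eq:curve} and Lemma~\ref{lem:span}(a), the coefficients in $\lambda$ of the blocks of $H(X(\gamma(u,\lambda)))$ span $\cA\otimes F(u)$. So the same entry stays nonzero when each $A_l$ is replaced by a suitable block of $H(\widehat X(\sigma'_l))$, where $\sigma'=(\sigma'_0,\ldots,\sigma'_v)$ are independent colors. By \eqref{eq:taylor}, applied with matrix units on the block superdiagonal, the part of degree $v$ in $E$ of $g(\widehat X_{\sigma'}+E)$ is nonzero. Let $w_0$ be its valuation, and let $-b_0$ bound the valuations of $H(\widehat X)$ from below.

Apply Lemma~\ref{lem:leading} with $h_1=0$. The realization $\bar g$ is defined everywhere, so \eqref{eq:leading} at $\sigma'$ gives $w_g\le Bv+w_0$. For any list of colors, the part of degree $l$ of $g(\widehat X_\sigma+\pi^BE)$ has valuation at least $Bl-(l+1)b_0$. For large $B$, this exceeds $Bv+w_0$ for all $l>v$. Hence $\bar g$ has degree at most $v<d$ at all points $(N\sigma,E)$. Tensoring with $I_N$ gives the same at all colored points.

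Now Lemma~\ref{lem:palette}(b), with $\delta=2^{j-1}$, gives an ordinary tower of height one, order less than $d$ and weight at most $4c^6S$. The generator $Y$ hits it, and we conclude from \eqref{eq:leading} as before.
\end{proof}

\subsection{The generator}

To start, take the tuple
\[
x_i\longmapsto\begin{pmatrix}0&u_1^i&0\\0&0&u_2^i\\0&0&0\end{pmatrix},
\]
pad it with zeros to dimension $p^2$, and round it. Call the result $G_0^{(n)}$. A realization of order at most $2$ is nonzero at this tuple. So $G_0^{(n)}$ hits all towers of type $0$, by Corollary~\ref{cor:round}.

Let $c_j$ be the least power of $p$ greater than $r2^{j-1}$, and put
\[
G_j^{(n)}=G_{j-1}^{(n)}\star_{c_j}G_{j-1}^{(nc_j^2)} .
\]
The dimension $N_j=p^2c_1\cdots c_j$ does not depend on $n$. By Lemma~\ref{lem:compose} and induction, $G_j^{(n)}$ hits all towers of type $j$ and weight at most $2^r/\prod_{i\le j}(4c_i^6)$.

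\begin{proposition}\label{prop:towers}
Let $h=O(\log s)$. There is a generator that hits all $n$-variate towers of height $h+1$ and weight at most $4s^2$. It has dimension $(\log s)^{O(\log\log s)}$, degree $ns^{O(\log\log s)}$, and $O((h+1)\log^2s\,(\log\log s)^3)$ parameters. It is computed by an explicit division-free circuit of size $n(\log s)^{O(\log\log s)}$.
\end{proposition}

\begin{proof}
Put $J=\rho+\lceil\log(h+1)\rceil$. Take for $r$ the least power of two with $2^r\ge4s^2\prod_{j\le J}(4c_j^6)$, and use $G_J^{(n)}$. The logarithm of the product is $O(\log^2(r(h+1)))$. Hence
\[
r=\Theta(\log s),\qquad J=O(\log\log s),\qquad 2^J=O((h+1)\log s).
\]
The dimension is $N_J\le p^2(pr2^J)^J=(\log s)^{O(\log\log s)}$.

The number $\kappa_j$ of parameters satisfies $\kappa_0=O(1)$ and $\kappa_j\le2\kappa_{j-1}+O(r2^j\log N_J)$. So $\kappa_J=O(rJ2^J\log N_J)$, which is the stated bound.

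The number of variables in the recursion never exceeds $nN_J^2$, so the generators at the bottom have degree $O(nN_J^2)$. Each round multiplies the degree by $2^{O(r)}$. So the final degree is $n2^{O(rJ)}=ns^{O(\log\log s)}$.

Finally, round $j$ makes $c_j+1$ recursive calls and, by repeated squaring, $n\poly(N_J)$ further operations. The total is $n\poly(N_J)$.
\end{proof}

\subsection{Characteristic zero}

Take $p=2$, and read the circuit of Proposition~\ref{prop:towers} over $\mathbb Z$. This gives a tuple $G^{\mathbb Z}$ that reduces to the generator modulo $2$ and obeys the same bounds.

\begin{lemma}\label{lem:charzero}
Over any field of characteristic zero, with $C$ equal to that field, $G^{\mathbb Z}$ hits all towers of height $h+1$ and weight at most $4s^2$.
\end{lemma}

\begin{proof}
The coefficients of such a tower $T$ lie in a finite extension $\cD$ of some $\mathbb Q(z_1,\ldots,z_l)$, and we may take $l\ge1$. Extend the $2$-adic Gauss valuation to $\cD$. This gives a discrete valuation ring $\cO$, with a uniformizer $\pi$ and an infinite residue field $F$ of characteristic two.

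Repeat the proof of Lemma~\ref{lem:leading} with this $\cO$, and with $C=k=F$, $N=1$, $X=0$ and $B=h_1=0$. All colors are now the empty tuple. The only change is that the base changes on the rows are lifted from $F$ to $\cO$. We obtain a tower $\bar T$ over $F$ with the same height and weight. Moreover, in each dimension, $\Delta_g$ is a nonzero constant times a polynomial over $\cO$ that reduces to $\Delta_{\bar g}$. The generator hits $\bar T$. Hence $\Delta_g(G^{\mathbb Z})\ne0$ for every $g\in T$.
\end{proof}

\subsection{Proofs of the main results}

\noindent\textbf{Proof of Theorem~\ref{thm:generator}.}
We may extend $\F$ to an infinite field. If $h\le\log s$, combine Propositions~\ref{prop:formula} and~\ref{prop:towers}, using Lemma~\ref{lem:charzero} in characteristic zero.

Otherwise, take $G$ for the size $s^{O(1)}$ and height $O(\log s)$ of Theorem~\ref{thm:balance}. Let $\Phi$ be nonzero, and let $\Psi$ be $\Phi$ or an inverted subformula of $\Phi$. Then $\Psi$ is nonzero, so an equivalent balanced formula $\Psi'$ is defined and invertible at $G$. By induction from the leaves, $\Psi$ is defined at $G$. So $\Psi(G)=\Psi'(G)$ is invertible.\qed

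\medskip\noindent\textbf{Proof of Theorem~\ref{thm:main}.}
Let $G$ have $\kappa$ parameters, and let $T$ be the tower of a nonzero formula $\Phi$. By Theorem~\ref{thm:generator} and Proposition~\ref{prop:formula}, $\prod_{g\in T}\Delta_g(G)$ is a nonzero polynomial. Its degree is at most some $D=ns^{O(\log\log s)}$ that does not depend on $\Phi$. Wherever this polynomial is nonzero, $\Phi$ is defined and invertible.

Let $R$ be a set of $2D$ scalars. In characteristic zero take $R=\{1,\ldots,2D\}$, and otherwise choose $R$ in the smallest finite field that is large enough. By the Schwartz--Zippel lemma, the polynomial is nonzero on at least half of $R^\kappa$. So
\[
\mathcal H=\{G(z):z\in R^\kappa\}
\]
is a strong hitting set. Its size is at most $(2D)^\kappa=(ns)^{O(\bar h\log^2s(\log\log s)^4)}$.

In characteristic zero, the recurrence for the degree also bounds the bit length of all integers in the computation by $(ns)^{O(\log\log s)}$. The bound on the running time follows.\qed

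\medskip\noindent\textbf{Proof of Corollary~\ref{cor:circuits}.}
A circuit of size $s$ unfolds into a formula of size $2^{O(s)}$ with the same domain and values. For this size, $G$ has dimension $s^{O(\log s)}$ and $\poly(s)$ parameters, and $\log|R|=O(s\log s)$. Query the circuit at $G(z)$ for a random $z\in R^\kappa$.\qed

\section{Future Directions}\label{sec:open}

\begin{itemize}
\item Can the dimension be made polylogarithmic? We lose a polylogarithmic factor in each of $O(\log\log s)$ rounds. Paying this factor only once would give a randomized polynomial-time test for rational circuits. Dimension $O(\log s)$ for ABPs would prove Conjecture~\ref{conj:bw} over infinite fields.
\item Is there an explicit hitting set of polynomial size and dimension $s^{o(1)}$? Our recursion uses independent parameters at all of its nodes.
\item Does Theorem~\ref{thm:main} hold uniformly in the characteristic? A commutator of $N\times N$ matrices can be a nonzero scalar only if $p$ divides $N$, so Lemma~\ref{lem:weyl} would need a substitute when $p$ is large.
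\end{itemize}

\end{document}
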